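\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,geometry}
\usepackage{hyperref}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\git}{/\!\!/}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\wt}{wt}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
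\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\title[K-stability of quiver moduli with many arrows]{K\"ahler--Ricci solitons and K-stability of quiver moduli with many arrows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Fano moduli space of representations of an acyclic quiver admits a K\"ahler--Ricci soliton once the multiplicities of the arrows exceed an explicit polynomial in the dimension vector. In this range it is K-polystable if and only if a barycenter condition holds, and the condition is automatic for trees. When the multiplicities grow proportionally, we also compute the stability threshold. As an application, Kronecker moduli with sufficiently many arrows are K\"ahler--Einstein. The results hold more generally for anticanonical quotients of representations of reductive groups with large multiplicities. The proofs combine Kempf's instability theorem with a concentration estimate on Okounkov bodies.
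\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A theorem of Wang and Zhu \cite{WZ04} says that every toric Fano manifold carries a K\"ahler--Ricci soliton, which is K\"ahler--Einstein exactly when the moment polytope has its barycenter at the origin. Berman and Berndtsson \cite{BB13} extended this to singular varieties, and Li \cite{Li11} showed that the same barycenter determines the greatest Ricci lower bound. Toric varieties are quotients of vector spaces by diagonalizable groups. One may therefore ask how much of this picture survives for quotients by non-abelian reductive groups.

In this paper, we answer this question for representations with large multiplicities. The main examples are the moduli spaces of quiver representations constructed by King \cite{Kin94}, which give a large supply of Fano varieties \cite{FRS21}. Their K-stability is the quiver counterpart of the problem on moduli of vector bundles on curves posed in \cite[\S 2.1.2]{XZ26}.

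Let $Q$ be a finite acyclic quiver with vertex set $I$ and at least one arrow, and let $\mathbf d\in\bZ_{>0}^I$. We write $M(Q,\mathbf d)$ for the moduli space of representations of dimension vector $\mathbf d$ that are semistable for the canonical stability parameter. Let $E$ be the set of pairs $e=(i,j)$ for which there is an arrow from $i$ to $j$. Let $m_e$ be the number of such arrows, and set $u_e:=d_id_j$. The torus $\bT:=\bG_m^E$ acts on $M(Q,\mathbf d)$ by rescaling the arrows. We place its anticanonical moment polytope in $\bR^E$ so that the weight zero lies at the point
\[
o:=(m_eu_e)_{e\in E},
\]
and we denote by $b\in\bR^E$ the barycenter of the Duistermaat--Heckman measure (see Section \ref{sec:quotient}). Thus $b=o$ means that the Futaki invariant vanishes on $\bT$. Our first theorem says that this is the only obstruction.

\begin{thm}\label{thm:quiver}
Assume that $m_e\geq 128\,|I|^2\big(\sum_{e'\in E}u_{e'}\big)^6$ for every $e\in E$. Then $M(Q,\mathbf d)$ is a $\bQ$-Fano variety admitting a K\"ahler--Ricci soliton. Moreover, the following are equivalent.
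\begin{enumerate}
\item $M(Q,\mathbf d)$ admits a K\"ahler--Einstein metric.
\item $M(Q,\mathbf d)$ is K-polystable.
\item $M(Q,\mathbf d)$ is K-semistable.
\item $b=o$.
\end{enumerate}
These conditions hold whenever the undirected graph $(I,E)$ has no cycles.
\end{thm}

The quiver with two vertices and $m$ arrows gives the \emph{Kronecker moduli space} $N(m;p,q)$ of $m$-tuples of $q\times p$ matrices. For this space we obtain a better constant.

\begin{thm}\label{thm:kronecker}
If $m>45(pq)^6$, then $N(m;p,q)$ is K-polystable and admits a K\"ahler--Einstein metric.
\end{thm}

When $p$ and $q$ are coprime, the varieties in Theorem \ref{thm: kronecker} are Fano manifolds of Picard number one and dimension $mpq-p^2-q^2+1$ \cite{FRS21}. For $p=1$ they are Grassmannians. For $2\leq p<q$, we are not aware of an earlier result giving a K\"ahler--Einstein metric on any of them.

When the graph has cycles, the moduli space is often K-unstable. In that case we determine its stability threshold $\delta$. Call $t\in\bR^E$ a \emph{circulation} if, at each vertex, the sum of the $t_e$ over incoming edges equals the sum over outgoing edges.

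\begin{thm}\label{thm:delta}
Fix $I$, $E$, $\mathbf d$ and positive integers $(\mu_e)_{e\in E}$. Let $Q_j$ be the quiver with multiplicities $m_e=j\mu_e$. For $j\gg0$ we have
\[
\delta(M(Q_j,\mathbf d))=\min_{e\in E}\frac{o_e}{b_e}.
\]
Let $t^\infty$ maximize $\prod_e t_e^{\mu_eu_e}$ among all $t\in\bR^E_{\geq0}$ such that $t-(\mu_eu_e)_e$ is a circulation. Then
\[
\lim_{j\to\infty}\delta(M(Q_j,\mathbf d))=\min_{e\in E}\frac{\mu_eu_e}{t_e^\infty}.
\]
The limit equals $1$ if and only if some function $I\to\bR$ increases by exactly $1$ along every arrow.
\end{thm}

If the moduli space is smooth, this number is its greatest Ricci lower bound \cite{BBJ21,CRZ19}. When it is less than $1$, it is computed by a one-parameter subgroup of $\bT$. By \cite[Theorem 1.1]{BLZ22}, the corresponding product test configuration is then an optimal destabilization.

These results are special cases of a theorem on linear quotients. Let $(U_e)_{e\in E}$ be a non-empty finite collection of vector spaces of dimensions $u_e\geq1$. Let
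\[
G\subset H:=\prod_{e\in E}\GL(U_e)
\]
be a connected reductive subgroup acting irreducibly on each $U_e$. To make the quotient projective, we assume that some central one-parameter subgroup of $G$ acts on each $U_e$ with a weight $c_e\geq1$. For integers $m_e>u_e$, set
\begin{equation}\label{eq:X}
V:=\bigoplus_{e\in E}\Hom(\bC^{m_e},U_e),\qquad X:=V\git_{\det V}\,G,\qquad \Gamma:=\prod_{e\in E}\GL(m_e).
\end{equation}
The group $\Gamma$ acts on $X$, its center is $\bT=\bG_m^E$, and $o,b\in\bR^E$ are defined as above. We use the constants
\begin{equation}\label{eq:constants}
u:=\max_e u_e,\qquad D:=\sum_e u_e^2,\qquad \ell:=\sum_e c_eu_e,\qquad m_0:=16\,\ell^2(u+1)^2(D+1),
\end{equation}
which do not depend on the multiplicities, and the numbers
\[
m:=\min_e m_e,\qquad \theta:=\min_e\frac{o_e}{b_e},\qquad \eta:=\min_e\frac{b_e}{o_e}.
\]

\begin{thm}\label{thm:main}
The quotient $X$ in \eqref{eq:X} is a $\bQ$-Fano variety, and the following hold.
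\begin{enumerate}
\item If $m>m_0$, then $X$ admits a K\"ahler--Ricci soliton. It is K-polystable and K\"ahler--Einstein if $b=o$, and it is K-unstable otherwise.
\item If $\theta^2\eta^2m>m_0$, then $\delta(X)=\theta$. Every $\Gamma$-invariant divisorial valuation computing $\delta(X)$ is induced by a rational one-parameter subgroup of $\bT$.
\end{enumerate}
\end{thm}

We briefly describe the proof. By \cite{Zhu21,HL23}, it suffices to consider $\Gamma$-invariant valuations. These restrict to invariant valuations on the homogeneous space $G\backslash H$, which is independent of the $m_e$. A product of maximal minors defines an anticanonical section $\sigma$. Kempf's theorem shows that, after twisting an invariant valuation $v$ by $\bT$, no anticanonical $\bQ$-divisor vanishes more along $v$ than $\sigma$ does. We then compare both the log discrepancy $A_X(v)$ and the expected vanishing order $S(v)$ with $v(\sigma)$. For a suitable size $\|v\|$, we prove
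\[
A_X(v)\geq v(\sigma)-(u+1)\|v\|\quad\text{ and }\quad S(v)\leq v(\sigma)-\eta\sqrt{m/m_0}\,(u+1)\|v\|.
\]
The factor $\sqrt m$ reflects the size of the fluctuations of the highest weights of $\Gamma$ in the anticanonical ring.

\begin{remark}
We make a few comments on earlier work and on the scope of the results.
\begin{enumerate}
\item Explicit criteria for K-stability are known for spherical varieties \cite{Del20} and for torus actions of complexity one \cite{IS17}. They rest on a description of the invariant degenerations. In our setting the complexity of the $\Gamma$-action is unbounded (see Remark \ref{rem:complexity}), and we use no such description.
\item Bounding $A_X(v)$ and $S(v)$ in terms of the largest vanishing order is the mechanism behind Tian's criterion \cite{Tia87}; see \cite{FO18,Fuj19b}. Donaldson \cite{Don08} applied that criterion to the almost homogeneous Mukai--Umemura threefold. What is new here is the gain of order $\sqrt m$ in Proposition \ref{prop:gain}.
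\item We do not settle the case of small multiplicities. In particular, we do not know whether every Kronecker moduli space is K-polystable, and we do not expect $m_0$ to be optimal. The method needs the group $\Gamma$, so it does not apply to moduli of vector bundles on curves.
\end{enumerate}
\end{remark}

Section \ref{sec:prelim} recalls the results on K-stability that we need. In Section \ref{sec:valuations}, we describe the quotient $X$ and its invariant valuations. The two estimates above are proved in Section \ref{sec:estimates}, where we also deduce Theorem \ref{thm:main}. Theorems \ref{thm:quiver}, \ref{thm:kronecker} and \ref{thm:delta} are proved in Section \ref{sec:applications}.

\section{Preliminaries}\label{sec:prelim}

We work over $\bC$. A \emph{$\bQ$-Fano variety} is a projective klt variety $X$ with $-K_X$ ample. On a singular variety, K\"ahler--Einstein metrics and solitons are understood in the weak sense of \cite{HL23}. Limits over $k$ are taken along sufficiently divisible integers.

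\subsection{Valuations and the stability threshold}

Let $X$ be an $n$-dimensional $\bQ$-Fano variety and $R_k:=H^0(X,-kK_X)$. A \emph{divisorial valuation} is a valuation $v=c\ord_F$ of $\bC(X)$, where $c\in\bQ_{>0}$ and $F$ is a prime divisor on a smooth birational model. We write $A_X(v)$ for its log discrepancy. For $0\neq s\in R_k$, we write $v(s)\geq 0$ for the value of $v$ on the $\bQ$-Cartier divisor of $s$. If $-kK_X$ is Cartier and base point free, the minimum of $v$ on $R_k$ is $0$.

For a non-zero rational $n$-form $\Omega$, set
\[
a(v;\Omega):=c\,(\ord_F(\Omega)+1).
\]
If $0\neq\sigma\in R_1$, then $\sigma^{-1}$ is a rational $n$-form, and the definition of the log discrepancy gives
\begin{equation}\label{eq:A}
A_X(v)=v(\sigma)+a(v;\sigma^{-1}).
\end{equation}
All of these quantities are $0$ for the trivial valuation.

A basis $(s_i)$ of $R_k$ is \emph{compatible} with $v$ if each subspace $\{v\geq j\}$ is spanned by some of the $s_i$. Using such bases, one defines \cite{FO18,BJ20}
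\[
S(v):=\lim_{k\to\infty}\frac{\sum_i v(s_i)}{k\dim R_k}\quad\text{ and }\quad \delta(X):=\inf_v\frac{A_X(v)}{S(v)},
\]
where $v$ runs through divisorial valuations. By \cite{Fuj19a,Li17}, $X$ is K-semistable if and only if $\delta(X)\geq1$. If $\bG_m$ acts non-trivially on $X$, then $\delta(X)\leq1$, since either the action or its inverse has non-positive Futaki invariant.

\subsection{Torus actions}\label{sec:torus}

Suppose a torus $\bT$ with cocharacter lattice $N$ acts on $X$. Let $v$ be a $\bT$-invariant valuation that is divisorial or trivial, and let $\xi\in N_\bQ$. The \emph{twist} $v_\xi$ is the $\bT$-invariant valuation with
\[
v_\xi\Big(\sum_\alpha f_\alpha\Big)=\min_\alpha\big(v(f_\alpha)+\langle\alpha,\xi\rangle\big),
\]
where $f_\alpha$ is a rational eigenfunction of weight $\alpha$. It is again divisorial or trivial; see \cite{Li22,XZ20}. The twist of the trivial valuation is denoted by $\wt_\xi$. The next lemma restates the formula for $A_X(v_\xi)$ in those papers.

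\begin{lem}\label{lem:twist}
If $\Omega$ is $\bT$-invariant, then $a(v_\xi;\Omega)=a(v;\Omega)$.
\end{lem}

\begin{proof}
We may assume the action is faithful. Then $X$ is equivariantly birational to $Z\times\bT$, and $\Omega=\Omega_Z\wedge d\log\tau_1\wedge\dots\wedge d\log\tau_r$, where the $\tau_i$ are coordinates on $\bT$. The valuation $v$ is the monomial combination of its restriction $v_Z$ to $\bC(Z)$ and a toric valuation. Twisting changes only the toric valuation. The form $\bigwedge d\log\tau_i$ has a simple pole along every toric divisor, so both sides equal $a(v_Z;\Omega_Z)$.
\end{proof}

The torus acts canonically on $R_k$. Choose a basis of eigenvectors $s_i$, of weights $\alpha_i$, that is compatible with $v$. For $\zeta\in N_\bR$, set
\[
S_\zeta(v):=\lim_{k\to\infty}\frac{\sum_i\exp\langle\alpha_i/k,\zeta\rangle\, v(s_i)}{k\sum_i\exp\langle\alpha_i/k,\zeta\rangle}
\quad\text{ and }\quad
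\alpha_\zeta:=\lim_{k\to\infty}\frac{\sum_i\exp\langle\alpha_i/k,\zeta\rangle\,\alpha_i}{k\sum_i\exp\langle\alpha_i/k,\zeta\rangle}.
\]
Note that $S_0=S$.

\subsection{Equivariant criteria}

Let $\Gamma$ be a connected reductive group acting on $X$, and let $\bT$ be the identity component of its center.

\begin{thm}[\cite{Zhu21}]\label{thm:zhuang}
The following hold.
\begin{enumerate}
\item If $\delta(X)<1$, then $\delta(X)$ is the infimum of $A_X(v)/S(v)$ over $\Gamma$-invariant divisorial valuations.
\item Suppose $X$ is K-semistable and every $\Gamma$-invariant divisorial valuation with $A_X(v)=S(v)$ equals $\wt_\xi$ for some $\xi\in N_\bQ$. Then $X$ is K-polystable.
\end{enumerate}
\end{thm}

Part (2) is the valuative form of Zhuang's theorem that equivariant K-polystability implies K-polystability. Indeed, a non-trivial normal $\Gamma$-equivariant test configuration with vanishing Futaki invariant is special by \cite{LX14}. It therefore comes from an invariant divisorial valuation with $A_X(v)=S(v)$, and it is a product when $v=\wt_\xi$.

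We also use the existence theorem of Han and Li, combined with their valuative criterion for $\Gamma$-uniform weighted Ding stability. The case $\zeta=0$ is due to Li \cite{Li22}.

\begin{thm}[\cite{HL23}]\label{thm:hanli}
Let $\zeta\in N_\bR$ satisfy $\alpha_\zeta=0$. Suppose there is $\varepsilon>0$ such that every $\Gamma$-invariant divisorial valuation $v$ has a twist with $A_X(v_\xi)\geq(1+\varepsilon)S_\zeta(v_\xi)$. Then $X$ admits a K\"ahler--Ricci soliton. If $\zeta=0$, it admits a K\"ahler--Einstein metric.
\end{thm}

\subsection{Okounkov bodies}

A flag of subvarieties on a smooth projective model of $X$, smooth at its last point, defines a valuation $\val\colon\bC(X)^\times\to\bZ^n$. We call it a \emph{flag valuation}. It takes exactly $\dim W$ values on the non-zero elements of a finite dimensional subspace $W\subset\bC(X)$. For $0\ne\sigma\in R_1$, its values on $\sigma^{-k}R_k$ have size $O(k)$. Given a prime divisor $F$ over $X$, we may choose the flag so that the first coordinate of $\val$ is $\ord_F$.

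\begin{thm}[\cite{KK12}; see also \cite{Bou14}]\label{thm:kk}
Let $\Sigma_k\subset\bZ^r$, for $k\geq1$, be non-empty sets with $\Sigma_k+\Sigma_{k'}\subset\Sigma_{k+k'}$. Suppose $\bigcup_k\frac1k\Sigma_k$ is bounded. Then its closure $K$ is convex, and the measures $k^{-\dim K}\sum_{y\in\Sigma_k}\delta_{y/k}$ converge weakly to a positive multiple of Lebesgue measure on $K$.
\end{thm}

\section{Invariant valuations on linear quotients}\label{sec:valuations}

In this section and the next, $X$ and $\Gamma$ are as in \eqref{eq:X}. We show that an invariant valuation is determined by its restriction to $G\backslash H$, and that it has a twist which is non-positive on regular functions.

\subsection{The quotient}\label{sec:quotient}

Choose bases of the $U_e$, so that a point of $V$ is a tuple $x=(x_e)$ of $u_e\times m_e$ matrices. The group $H$ acts on the left, and $\Gamma$ acts on functions by $(\gamma f)(x)=f(x\gamma)$. By definition, $X=\Proj\bigoplus_kR_k$, where
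\[
R_k:=\{s\in\cO(V)\mid s(gx)=\det(g|_V)^k\,s(x)\text{ for all }g\in G\}.
\]
This ring is finitely generated and normal, and $R_0=\bC$ since the $c_e$ are positive.

Let $h_e$ be the square matrix formed by the first $u_e$ columns of $x_e$, and set
\[
\sigma:=\prod_e\det(h_e)^{m_e}\in R_1.
\]
Where $\sigma\neq0$, we write $x_e=(h_e,h_ez_e)$. The entries of the matrices $z_e$ are coordinates on an affine space $\bA$, and
\[
X_\sigma:=\{\sigma\neq0\}=Y\times\bA,\quad\text{ where }Y:=G\backslash H.
\]
The variety $Y$ is smooth and affine. Since $G$ and $H$ are connected and reductive, $Y$ carries an $H$-invariant volume form $\omega$. Note that $(Y,\omega)$ does not depend on the $m_e$.

\begin{lem}\label{lem:fano}
The variety $X$ is $\bQ$-Fano and $H^0(X,-kK_X)=R_k$. Up to a constant, $\sigma^{-1}=\omega\wedge dz$. Moreover, $\delta(X)\leq1$.
\end{lem}

\begin{proof}
Let $V^\circ\subset V$ be the locus where every $x_e$ has rank $u_e$. Its complement has codimension $\min_e(m_e-u_e+1)\geq2$. It is the union of the sets $\{\gamma\sigma\neq0\}$ for $\gamma\in\Gamma$. Hence $V^\circ$ is the full preimage of a smooth open set $X^\circ\subset X$ under the quotient map $V^{\rm ss}\to X$, and $V^\circ\to X^\circ$ is a $G$-torsor. A prime divisor on $X$ is Cartier at its generic point, so its preimage contains a divisor. Thus $X\setminus X^\circ$ has codimension at least $2$.

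The group $G$ acts trivially on $\det\Lie(G)$. Therefore $-K_{X^\circ}$ is the descent of $\cO_{V^\circ}\otimes\det V$. It follows that $H^0(X,-kK_X)=R_k$ and that $-K_X$ is $\bQ$-Cartier and ample. A $\bQ$-Gorenstein reductive quotient of a smooth variety is klt \cite{Sch05,BGLM24}.

On the set $\{\sigma\neq0\}\subset V$, we have
\[
\frac{dx}{\sigma}=\pm\Big(\bigwedge_e\frac{dh_e}{\det(h_e)^{u_e}}\Big)\wedge dz.
\]
The first factor is an invariant volume form on $H$. Contracting with a generator of $\det\Lie(G)$ gives the formula for $\sigma^{-1}$. Finally, $X^\circ$ maps $\Gamma$-equivariantly onto $H\backslash V^\circ$, a product of positive dimensional Grassmannians. So some $\bG_m\subset\Gamma$ acts non-trivially on $X$, and $\delta(X)\leq1$.
\end{proof}

By Schur's lemma, the connected center of $G$ acts on $U_e$ through a character $\chi_e$. Set
\[
\Lambda:=\Big\{t\in\bR^E\ \Big|\ \sum_et_e\chi_e=0\Big\}\quad\text{ and }\quad P:=(o+\Lambda)\cap\bR^E_{\geq0}.
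\]
We have $\sum_ec_et_e=0$ on $\Lambda$. So $P$ is a rational polytope, and $o$ lies in its relative interior. The multidegree of any multihomogeneous element of $\cO(Y)$ lies in $\Lambda$.

The form $\omega\wedge dz$ is $\bT$-invariant. Hence an element of $R_k$ of multidegree $t$ has weight $t-ko$ for the canonical action of $\bT$, and $t\in kP$. We put
\[
b_\zeta:=o+\alpha_\zeta\in P\quad\text{ and }\quad b:=b_0.
\]
Since $\sum c_eb_e=\sum c_eo_e$, we have $\theta,\eta\leq1$, and $\theta=1$ if and only if $b=o$.

Let $\cU\subset\cO(Y)^\times$ be the group of $G$-invariant monomials $\prod_e\det(h_e)^{n_e}$ with $n_e\in\bZ$. A character of $G$ is trivial as soon as it is trivial on the connected center. So a monomial lies in $\cU$ if and only if its multidegree $(u_en_e)_e$ lies in $\Lambda$. In particular, the multidegree identifies $\cU$ with a lattice spanning $\Lambda$.

\subsection{Reduction to a homogeneous space}

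The \emph{Gauss extension} to $Y\times\bA$ of a valuation $\bar v$ on $Y$ is defined by $\sum_\beta f_\beta z^\beta\mapsto\min_\beta\bar v(f_\beta)$, where $f_\beta\in\cO(Y)$. The Gauss extension of $c\ord_F$ is $c\ord_{F\times\bA}$.

\begin{lem}\label{lem:gauss}
Let $v$ be a $\Gamma$-invariant divisorial valuation on $X$. Its restriction $\bar v$ to $\bC(Y)$ is $H$-invariant and divisorial, and $v$ is the Gauss extension of $\bar v$. In addition,
\[
A_X(v)=v(\sigma)+a(\bar v;\omega).
\]
\end{lem}

\begin{proof}
The upper left blocks form a copy of $H$ in $\Gamma$. It preserves $\cO(Y)$ and acts on it by right translation. So $\bar v$ is $H$-invariant.

Each coordinate $z_{e,ij}$ is a ratio of two maximal minors, and exchanging the columns $i$ and $u_e+j$ of $x_e$ inverts it. Thus $v(z_{e,ij})=0$. The group $\Gamma$ also contains all translations of $\bA$. Therefore each subspace $\{v\geq j\}$ of $\cO(Y)[z]$ is stable under multiplication by the coordinates and under differentiation with respect to them. The constant term of $f\in\cO(Y)[z]$ is $\sum_\beta(-z)^\beta\partial^\beta f/\beta!$. Applying this to the derivatives of $f$, we see that every coefficient $f_\beta$ satisfies $v(f_\beta)\geq v(f)$. Hence $v$ is the Gauss extension of $\bar v$.

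In particular $\bar v$ is non-trivial. It is divisorial, being a non-trivial restriction of a divisorial valuation. The last formula follows from \eqref{eq:A} and Lemma \ref{lem:fano}.
\end{proof}

\subsection{Normalized valuations}

\begin{defn}
A $\Gamma$-invariant valuation $v$ is \emph{normalized} if it vanishes on $\cU$.
\end{defn}

Let $v$ be any $\Gamma$-invariant divisorial valuation. There is $\xi\in\bQ^E$ such that $v(f)=\langle\deg f,\xi\rangle$ for all $f\in\cU$. Since $\bT$ is central, $v_0:=v_{-\xi}$ is $\Gamma$-invariant. Thus
\begin{equation}\label{eq:normalize}
v=(v_0)_\xi,\quad\text{ where $v_0$ is normalized, and either divisorial or trivial.}
\end{equation}

The next statement is a valuative form of Luna's theorem on closed orbits \cite{Lun75}. We derive it from the following result of Kempf \cite{Kem78}: for a representation of a semisimple group, the stabilizer of a non-zero unstable vector lies in a proper parabolic subgroup.

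\begin{prop}\label{prop:kempf}
If $v$ is a normalized divisorial valuation, then $v(f)\leq0$ for every non-zero $f\in\cO(X_\sigma)$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:gauss}, it is enough to treat $f\in\cO(Y)$. Suppose $v(f)>0$. Since $v$ is $\bT$-invariant, we may assume $f$ is multihomogeneous. After taking a power and multiplying by an element of $\cU$, we may assume it has multidegree $0$.

The $H$-translates of $f$ then span a finite dimensional representation $W$ of $\prod_e\PGL(U_e)$, on which $v$ is positive. Evaluation at the base point of $Y=G\backslash H$ is a non-zero vector $\mathrm{ev}\in W^*$ fixed by $G$.

Let $F\in(\Sym^jW)^H$ with $j>0$. The image of $F$ in $\cO(Y)$ is $H$-invariant, so it is the constant $F(\mathrm{ev})$. This constant has positive valuation, so it is zero. Hence $\mathrm{ev}$ is unstable. By Kempf's theorem, $G$ lies in a proper parabolic subgroup of $H$. It therefore preserves a proper non-zero subspace of some $U_e$, a contradiction.
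\end{proof}

\section{Stability thresholds via convex bodies}\label{sec:estimates}

In this section, we express $S_\zeta(v)$ as an integral over a convex body whose dimension is bounded independently of the $m_e$. We then estimate $A_X(v)$ and $S_\zeta(v)$ and prove Theorem \ref{thm:main}.

\subsection{The body of highest weight vectors}\label{sec:body}

The following construction goes back to Okounkov \cite{Oko96}. For a dominant weight $\nu=(\nu_{e,i})_{e\in E,\,1\leq i\leq u_e}$ of $H$, let $\cA_\nu\subset\cO(Y)$ be the space of highest weight vectors of weight $\nu$. Fix a flag valuation $\val$ on $\bC(X)$. The set
\[
\Sigma:=\{(\nu,\val(f))\mid 0\neq f\in\cA_\nu\}
\]
is a semigroup. Let $\cC$ be the closed convex cone that it generates. On $\cC$ we have the linear functions $\nu_{e,i}$ and the affine functions
\[
\lambda_{e,i}:=\nu_{e,i}+m_e\quad\text{ and }\quad t_e:=\sum_i\lambda_{e,i}.
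\]
Set
\[
K:=\{y\in\cC\mid\lambda_{e,i}(y)\geq0\text{ for all }e,i\}.
\]
Let $\Delta$ be the product of those functions $\nu_{e,i}-\nu_{e,j}$, with $i<j$, that do not vanish identically on $\cC$. Each factor is non-negative on $\cC$. Put $w_e:=m_e-u_e$, and let $\mu_\zeta$ be the probability measure on $K$ proportional to
\begin{equation}\label{eq:density}
\exp\langle t,\zeta\rangle\cdot\prod_{e,i}\lambda_{e,i}^{w_e}\cdot\Delta\,dy.
\end{equation}

\begin{prop}\label{prop:body}
The following hold.
\begin{enumerate}
\item $K$ is compact, and $\dim K+\deg\Delta\leq D$.
\item $t(K)=P$. For each $t'\in P$ there is $y\in K$ with $\lambda_{e,i}(y)=t'_e/u_e$ for all $e,i$.
\item $b_\zeta=\int_Kt\,d\mu_\zeta$.
\item Let $v=c\ord_F$ be $\Gamma$-invariant, and suppose the first coordinate of $\val$ is $\ord_F$. Let $\psi$ be the linear function on $\cC$ with $\psi(\nu,\val(f))=-v(f)$. Then
\[
v(\sigma)=\max_K\psi\quad\text{ and }\quad S_\zeta(v)=v(\sigma)-\int_K\psi\,d\mu_\zeta.
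\]
\end{enumerate}
\end{prop}

\begin{proof}
By the Cauchy decomposition, the highest weight vectors of $\Gamma$ in $\cO(V)$ involve only the matrices $h_e$. They are exactly the highest weight vectors of $H$ in $\cO(H)$ whose weights have non-negative entries. Consequently, the spaces of highest weight vectors in $R_k$ are
\[
\sigma^k\cA_\nu,\quad\text{ where }\nu_{e,i}+km_e\geq0\text{ for all }e,i.
\]
The weight of $\sigma^k\cA_\nu$ for $\GL(m_e)$ is $(\nu_{e,1}+km_e,\dots,\nu_{e,u_e}+km_e,0,\dots,0)$.

Let $\Sigma_k:=\Sigma\cap kK$. These sets satisfy the hypotheses of Theorem \ref{thm:kk}. The union of the $\frac1k\Sigma_k$ is dense in $K$, because the inequalities defining $K$ in $\cC$ are strict at the origin. So $K$ is compact.

The cardinality of $\Sigma_k$ is the total dimension of the spaces of highest weight vectors in $R_k$. These vectors are polynomials of degree $O(k)$. They lie in the algebra spanned by all highest weight vectors of $\cO(V)$, which is finitely generated of dimension $\sum_eu_e(u_e+1)/2$. Theorem \ref{thm:kk} gives $\dim K\leq\sum_eu_e(u_e+1)/2$. As $\deg\Delta\leq\sum_eu_e(u_e-1)/2$, this proves (1).

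Multidegrees of elements of $\cO(Y)$ lie in $\Lambda$, so $t(K)\subset P$. The elements of $\cU$ are highest weight vectors for which $\nu_{e,i}$ does not depend on $i$. They span a linear subspace of $\cC$, which $t-o$ maps onto $\Lambda$. This proves (2).

The irreducible representation of $\GL(m_e)$ with highest weight $(l_1,\dots,l_{u_e},0,\dots,0)$ has dimension
\[
\prod_{i<j\leq u_e}\frac{l_i-l_j+j-i}{j-i}\cdot\prod_{i\leq u_e<j\leq m_e}\frac{l_i+j-i}{j-i}.
\]
A factor with $l_i=l_j$ equals $1$. So the irreducible $\Gamma$-module attached to $y\in\Sigma_k$ has dimension
\[
C\,k^{\deg\Delta+\sum_eu_ew_e}\Big(\Delta(y/k)\prod_{e,i}\lambda_{e,i}(y/k)^{w_e}+O(1/k)\Big)
\]
for a constant $C>0$, uniformly in $y$. Its multidegree is $k\,t(y/k)$. Now (3) follows from Theorem \ref{thm:kk}.

For (4), note that the subspaces $\{v\geq j\}\subset R_k$ are $\Gamma$-submodules, so they are determined by their highest weight vectors. Hence the values of $v$ on a compatible basis of eigenvectors are the numbers $kv(\sigma)-\psi(y)$ for $y\in\Sigma_k$, each repeated according to the dimension above. Their minimum is $0$ for $k$ sufficiently divisible, which gives the first formula. Theorem \ref{thm:kk} gives the second.
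\end{proof}

By (2) and (3), each $b_\zeta$ lies in the relative interior of $P$. In particular, its coordinates are positive.

\subsection{A lower bound for the log discrepancy}

Let $v$ be a normalized divisorial valuation, and choose $\val$ and $\psi$ as in Proposition \ref{prop:body} (4). By Proposition \ref{prop:kempf},
\begin{equation}\label{eq:psi}
\psi\geq0\quad\text{ on }\cC.
\end{equation}
We define
\[
\|v\|:=\max\{\psi(y)\mid y\in\cC,\ \nu_{e,i}(y)\geq-1\text{ for all }e,i\}.
\]
The maximum is taken over a closed subset of $K$, so it exists.

\begin{prop}\label{prop:discrepancy}
A normalized divisorial valuation $v$ satisfies
\[
0<v(\sigma)\leq(\max_em_e)\,\|v\|\quad\text{ and }\quad A_X(v)\geq v(\sigma)-(u+1)\|v\|.
\]
\end{prop}

\begin{proof}
If $v(\sigma)=0$, then $v$ has its center on $X_\sigma$, so $v\geq0$ on $\cO(X_\sigma)$. Proposition \ref{prop:kempf} then forces $v$ to be trivial. Hence $v(\sigma)>0$. The upper bound follows from $v(\sigma)=\max_K\psi$ by scaling.

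For the last inequality, we compare $X$ with a quotient of small multiplicities. Let $X'$, $R'_k$, $\sigma'$ and $\bA'$ be defined using the multiplicities $m'_e=u+1$. Let $v'$ be the Gauss extension of $\bar v$ to $Y\times\bA'$. By Lemma \ref{lem:fano}, $X'$ is klt, so \eqref{eq:A} gives
\[
0<A_{X'}(v')=v'(\sigma')+a(\bar v;\omega).
\]
In view of Lemma \ref{lem:gauss}, it remains to show that $v'(\sigma')\leq(u+1)\|v\|$.

Choose $k>0$ and $s\in R'_k$ with $v'(s)=0$. Write $s/\sigma'^k=\sum_\beta f_\beta z^\beta$ with $f_\beta\in\cO(Y)$. Some coefficient $f=f_\beta$ has $\bar v(f)=-kv'(\sigma')$. Since $s(h,hz)$ is a polynomial in $h$ and $z$, the function $\sigma'^kf$ is a polynomial in $h$. The same holds for every element of the $H$-module generated by $f$. So the highest weights $\nu$ of this module satisfy $\nu_{e,i}\geq-k(u+1)$.

Decompose the module into irreducible summands. The valuation $\bar v$ is constant on the non-zero elements of each summand, and on one of them it is at most $\bar v(f)$. A highest weight vector of that summand gives a point $y\in\Sigma$ with
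\[
kv'(\sigma')\leq\psi(y)\leq k(u+1)\|v\|.\qedhere
\]
\end{proof}

\subsection{An upper bound for the expected vanishing order}

We first rewrite the density \eqref{eq:density}. Let $t^*\in P$ maximize
\begin{equation}\label{eq:mode}
\langle t,\zeta\rangle+\sum_eu_ew_e\log t_e,
\end{equation}
and set $\lambda_e^*:=t_e^*/u_e$. All coordinates of $t^*$ are positive. So $t^*$ is a critical point of \eqref{eq:mode} on $o+\Lambda$, that is,
\[
\langle t-t^*,\zeta\rangle+\sum_e\frac{w_e}{\lambda_e^*}(t_e-t_e^*)=0\quad\text{ for all }t\in P.
\]
Put $\phi(r):=r-1-\log r$. The last identity shows that $\mu_\zeta$ is proportional to $\exp(-\Phi)\,\Delta\,dy$, where
\[
\Phi:=\sum_{e,i}w_e\,\phi(\lambda_{e,i}/\lambda_e^*).
\]
The function $\Phi\colon K\to[0,\infty]$ is convex. By Proposition \ref{prop:body} (2), there is $y^*\in K$ with $\lambda_{e,i}(y^*)=\lambda_e^*$ for all $e,i$. It satisfies $\Phi(y^*)=0$.

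The next lemma adapts the classical homothety argument for the centroid of a convex body.

\begin{lem}\label{lem:homothety}
The following hold.
\begin{enumerate}
\item For every $e$, we have $u_ew_e\,\phi(b_{\zeta,e}/t_e^*)\leq D$.
\item If $\psi$ is a non-negative affine function on $K$, and $y_1\in K$ has $\Phi(y_1)<\infty$, then
\[
\int_K\psi\,d\mu_\zeta\geq\frac{\psi(y_1)}{D+1+\Phi(y_1)}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
For $0<c<1$, let $\rho_c(y):=(1-c)y_1+cy$. This map sends $K$ into itself and has Jacobian $c^{\dim K}$. We have $\Delta\circ\rho_c\geq c^{\deg\Delta}\Delta$ and $\Phi\circ\rho_c\leq(1-c)\Phi(y_1)+c\,\Phi$. Changing variables and using Proposition \ref{prop:body} (1), we get
\begin{equation}\label{eq:homothety}
\mu_\zeta(\rho_c(K))\geq c^D\exp\big(-(1-c)\Phi(y_1)\big)\int_K\exp\big((1-c)\Phi\big)\,d\mu_\zeta.
\end{equation}

For (1), take $y_1=y^*$. Then $1\geq c^D\big(1+(1-c)\int\Phi\,d\mu_\zeta\big)$. Letting $c\to1$ gives $\int\Phi\,d\mu_\zeta\leq D$. Since $\phi$ is convex and non-negative, $\Phi\geq u_ew_e\,\phi(t_e/t_e^*)$. Now apply Jensen's inequality and Proposition \ref{prop:body} (3).

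For (2), the right side of \eqref{eq:homothety} is at least $c^{D+\Phi(y_1)}$, because $\exp(c-1)\geq c$ and $\Phi\geq0$. On $\rho_c(K)$ we have $\psi\geq(1-c)\psi(y_1)$. Therefore
\[
\int_K\psi\,d\mu_\zeta\geq\psi(y_1)\int_0^1\mu_\zeta\{\psi\geq(1-c)\psi(y_1)\}\,dc\geq\psi(y_1)\int_0^1c^{D+\Phi(y_1)}\,dc.\qedhere
\]
\end{proof}

\begin{prop}\label{prop:gain}
Assume $m\geq m_0$. Let $\zeta\in\bR^E$ and set $\eta_\zeta:=\min_eb_{\zeta,e}/o_e$. Every normalized divisorial valuation $v$ satisfies
\[
S_\zeta(v)\leq v(\sigma)-\eta_\zeta\sqrt{m/m_0}\,(u+1)\|v\|.
\]
\end{prop}

\begin{proof}
We move from $y^*$ in a direction realizing $\|v\|$, as far as the bound $\Phi\leq D+1$ allows.
\smallskip

\textit{Step 1. The position of $y^*$.}
We have $m\geq m_0\geq64(D+1)$ and $u\leq D$, so $w_e\geq4D$. Lemma \ref{lem:homothety} (1) gives $\phi(b_{\zeta,e}/t_e^*)\leq\frac14<\phi(2)$. Hence $b_{\zeta,e}<2t_e^*$, and
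\begin{equation}\label{eq:lambda}
\lambda_e^*\geq\tfrac12\,\eta_\zeta m_e.
\end{equation}

\textit{Step 2. The direction.}
Choose $y_0\in\cC$ with $\psi(y_0)=\|v\|$ and $\nu_{e,i}(y_0)\geq-1$. Set $r_{e,i}:=\nu_{e,i}(y_0)+1\geq0$. Since $\sum_{e,i}c_e\nu_{e,i}=0$ on $\cC$, we have $\sum c_er_{e,i}=\ell$. So $r:=\sum r_{e,i}$ lies in $[0,\ell]$. As $\sum_eu_e\leq\ell$, we obtain
\begin{equation}\label{eq:nu}
\sum_{e,i}\nu_{e,i}(y_0)^2=\sum_{e,i}(r_{e,i}-1)^2\leq r^2-2r+\ell\leq\ell^2.
\end{equation}

\textit{Step 3. The estimate.}
Set
\[
s:=\frac{\eta_\zeta\sqrt{m(D+1)}}{2\ell}\quad\text{ and }\quad y_1:=y^*+sy_0\in\cC.
\]
By \eqref{eq:lambda}, $s/\lambda_e^*\leq\sqrt{(D+1)/m}\leq\frac12$. Thus
\[
\frac{\lambda_{e,i}(y_1)}{\lambda_e^*}=1+\frac{s\,\nu_{e,i}(y_0)}{\lambda_e^*}\geq\frac12,
\]
and $y_1\in K$. We have $\phi(1+x)\leq x^2$ for $x\geq-\frac12$. Together with \eqref{eq:lambda}, \eqref{eq:nu} and $w_e\leq m_e$, this gives
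\[
\Phi(y_1)\leq s^2\sum_{e,i}\frac{w_e\,\nu_{e,i}(y_0)^2}{(\lambda_e^*)^2}\leq\frac{4s^2\ell^2}{\eta_\zeta^2m}=D+1.
\]
By \eqref{eq:psi}, $\psi$ is non-negative on $K$ and $\psi(y_1)\geq s\|v\|$. Lemma \ref{lem:homothety} (2) now yields
\[
\int_K\psi\,d\mu_\zeta\geq\frac{s\|v\|}{2(D+1)}=\frac{\eta_\zeta\sqrt m}{4\ell\sqrt{D+1}}\,\|v\|=\eta_\zeta\sqrt{m/m_0}\,(u+1)\|v\|.
\]
We conclude by Proposition \ref{prop:body} (4).
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

We split the proof into three statements. The first holds for all multiplicities $m_e>u_e$.

\begin{lem}\label{lem:upper}
We have $\delta(X)\leq\theta$. If $\theta<1$, then $A_X(\wt_\xi)\leq\theta S(\wt_\xi)$ for some $\xi\in\bZ^E$ with $\wt_\xi$ non-trivial.
\end{lem}

\begin{proof}
If $\theta=1$, this is part of Lemma \ref{lem:fano}. Otherwise choose $e$ with $\theta=o_e/b_e<1$. Let $\xi$ be the corresponding basis vector of $\bZ^E$, and let $v:=\wt_\xi$. For $s\in R_k$ of multidegree $t$, we have $v(s)=kv(\sigma)+t_e-ko_e$. The minimum of these values is $0$ for $k$ sufficiently divisible, so $v(\sigma)\leq o_e$. Averaging them gives $S(v)=v(\sigma)+b_e-o_e>0$. By \eqref{eq:A} and Lemma \ref{lem:twist}, $A_X(v)=v(\sigma)$. Hence
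\[
\frac{A_X(v)}{S(v)}=\frac{v(\sigma)}{v(\sigma)+b_e-o_e}\leq\frac{o_e}{b_e}.\qedhere
\]
\end{proof}

\begin{thm}[=Theorem \ref{thm:main} (2)]\label{thm:threshold}
If $\theta^2\eta^2m>m_0$, then $\delta(X)=\theta$. Every $\Gamma$-invariant divisorial valuation computing $\delta(X)$ equals $\wt_\xi$ for some $\xi\in\bQ^E$.
\end{thm}

\begin{proof}
Let $v$ be a $\Gamma$-invariant divisorial valuation, and write $v=(v_0)_\xi$ as in \eqref{eq:normalize}. By \eqref{eq:A} and Lemma \ref{lem:twist},
\[
A_X(v)-v(\sigma)=A_X(v_0)-v_0(\sigma).
\]
For $s\in R_k$ of multidegree $t$, we have $v(s/\sigma^k)=v_0(s/\sigma^k)+\langle t-ko,\xi\rangle$. Hence
\[
S(v)-v(\sigma)=S(v_0)-v_0(\sigma)+\langle b-o,\xi\rangle.
\]
It follows that $A_X(v)-\theta S(v)=B_1+B_2$, where
\begin{align*}
B_1&:=\big(A_X(v_0)-v_0(\sigma)\big)+\theta\big(v_0(\sigma)-S(v_0)\big),\\
B_2&:=(1-\theta)\,v(\sigma)-\theta\,\langle b-o,\xi\rangle.
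\end{align*}

If $v_0$ is trivial, then $B_1=0$. Otherwise, as $m>m_0$, Propositions \ref{prop:discrepancy} and \ref{prop:gain} give
\[
B_1\geq\big(\theta\eta\sqrt{m/m_0}-1\big)(u+1)\|v_0\|>0.
\]

We claim that $B_2\geq0$. If $\theta=1$, then $b=o$ and $B_2=0$. Assume $\theta<1$. For a rational point $t\in P$ and $k$ sufficiently divisible, the section $s=\prod_e\det(h_e)^{kt_e/u_e}$ lies in $R_k$, and $s/\sigma^k\in\cU$. The inequality $v(s)\geq0$ reads
\[
v(\sigma)\geq\langle o-t,\xi\rangle.
\]
By continuity this holds for all $t\in P$. The point $t=(o-\theta b)/(1-\theta)$ lies in $o+\Lambda$, and its coordinates are non-negative by the definition of $\theta$. So it lies in $P$. It satisfies $(1-\theta)(o-t)=\theta(b-o)$, which proves the claim.

Thus $A_X(v)\geq\theta S(v)$, and equality forces $v=\wt_\xi$. Since $\theta\leq1$, Theorem \ref{thm:zhuang} (1) gives $\delta(X)\geq\theta$. The reverse inequality is Lemma \ref{lem:upper}.
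\end{proof}

\begin{thm}\label{thm:soliton}
If $m>m_0$, then $X$ admits a K\"ahler--Ricci soliton. If in addition $b=o$, then $X$ admits a K\"ahler--Einstein metric.
\end{thm}

\begin{proof}
The measure $t_*\mu_0$ has support $P$, and $o$ lies in the relative interior of $P$. So the convex function $\zeta\mapsto\int\exp\langle t-o,\zeta\rangle\,d\mu_0$ is proper on $\bR^E/\Lambda^\perp$. At a minimizer $\zeta$ we have $b_\zeta=o$. This means that $\alpha_\zeta=0$ and $\eta_\zeta=1$. If $b=o$, we take $\zeta=0$.

Let $v$ be a $\Gamma$-invariant divisorial valuation with normalized twist $v_0$. If $v_0$ is non-trivial, Propositions \ref{prop:discrepancy} and \ref{prop:gain} give
\[
A_X(v_0)-S_\zeta(v_0)\geq\big(\sqrt{m/m_0}-1\big)(u+1)\|v_0\|
\quad\text{ and }\quad
S_\zeta(v_0)\leq(\max_em_e)\,\|v_0\|.
\]
Hence $A_X(v_0)\geq(1+\varepsilon)S_\zeta(v_0)$ for a constant $\varepsilon>0$ independent of $v$. If $v_0$ is trivial, both sides vanish. Theorem \ref{thm:hanli} now applies.
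\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The variety $X$ is $\bQ$-Fano by Lemma \ref{lem:fano}, and part (2) is Theorem \ref{thm:threshold}. Assume $m>m_0$. The metrics in part (1) are provided by Theorem \ref{thm:soliton}. If $b\neq o$, then $\delta(X)\leq\theta<1$ by Lemma \ref{lem:upper}, so $X$ is K-unstable. If $b=o$, then $\theta=\eta=1$, and $X$ is K-polystable by Theorems \ref{thm:threshold} and \ref{thm:zhuang} (2).
\end{proof}

\section{Applications}\label{sec:applications}

We begin with representations that have a single isotypic component.

\begin{cor}\label{cor:isotypic}
Let $U$ be an irreducible representation of dimension $u$ of a connected semisimple group $G_0$. If $m>45u^6$, then $\bP(U^{\oplus m})\git G_0$ is a K-polystable $\bQ$-Fano variety and admits a K\"ahler--Einstein metric.
\end{cor}

\begin{proof}
For $u=1$ the quotient is a projective space, so assume $u\geq2$. Let $G\subset\GL(U)$ be generated by the scalars and the image of $G_0$. Then $X=\bP(U^{\oplus m})\git G_0$. We have $\Lambda=0$, so $b=o$. We may take $\ell=u$, and $D=u^2$. Thus
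\[
m_0=16u^2(u+1)^2(u^2+1)\leq45u^6,
\]
and Theorem \ref{thm:main} (1) applies.
\end{proof}

For instance, $\bP(\mathfrak{sl}_r^{\oplus m})\git\PGL(r)$, which parametrizes $m$-tuples of traceless matrices up to conjugation and scaling, is K\"ahler--Einstein for $r\geq 2$ and $m>45(r^2-1)^6$.

\begin{proof}[Proof of Theorem \ref{thm:kronecker}]
Apply Corollary \ref{cor:isotypic} to $G_0=\mathrm{SL}(p)\times\mathrm{SL}(q)$ and $U=\Hom(\bC^p,\bC^q)$.
\end{proof}

\begin{remark}\label{rem:complexity}
The description $X_\sigma=Y\times\bA$ shows that a general orbit of a Borel subgroup of $\Gamma$ on $X$ has the same codimension as a general $G$-orbit on the complete flag variety of $H$. For $N(m;p,q)$ with $m>pq$, this codimension is at least $\binom{pq}{2}-p^2-q^2+2$. So it is at least $4$ when $2\leq p<q$, and it is unbounded.
\end{remark}

We now turn to general quivers. For $e=(i,j)\in E$, let $U_e:=\Hom(\bC^{d_i},\bC^{d_j})$. Let $G$ be the image of $\prod_i\GL(d_i)$ in $H$. Since $Q$ has no loops, each $U_e$ is irreducible. The space $V$ is the representation space of $Q$, and the canonical stability parameter is the one given by the character $\det V$. Thus $X=M(Q,\mathbf d)$ by \cite{Kin94}. The connected center of $G$ is the image of $\bG_m^I$, so $\Lambda$ is the space of circulations.

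Since $Q$ is acyclic, we may number its vertices $1,\dots,|I|$ so that every arrow increases the number. This numbering defines a central one-parameter subgroup with weights $1\leq c_e\leq|I|-1$.

\begin{proof}[Proof of Theorem \ref{thm:quiver}]
Set $\bar u:=\sum_eu_e$. Then $\ell<|I|\,\bar u$, $u+1\leq2\bar u$ and $D+1\leq2\bar u^2$. Hence
\[
m_0<128\,|I|^2\bar u^6\leq m.
\]
Theorem \ref{thm:main} (1) gives the soliton, the equivalence of (2), (3) and (4), and the implication from (4) to (1). The implication from (1) to (2) is Berman's theorem \cite{Ber16}. A graph without cycles has no non-zero circulation, so in that case $P=\{o\}$ and $b=o$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:delta}]
Let $P_1$ be the polytope over which $t^\infty$ is defined, so that $P=jP_1$. Let $t^*$ maximize \eqref{eq:mode} with $\zeta=0$. Then $t^*/j$ maximizes
\[
\sum_eu_e(\mu_e-u_e/j)\log t_e
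\]
on $P_1$. The maximizer of such a function is unique and depends continuously on the positive coefficients. Hence $t^*/j\to t^\infty$. As $w_e\to\infty$, Lemma \ref{lem:homothety} (1) gives $b_e/t_e^*\to1$. Therefore $b/j\to t^\infty$.

It follows that $\theta$ and $\eta$ have positive limits, so $\theta^2\eta^2m>m_0$ for $j\gg0$. Theorem \ref{thm:main} (2) then gives both formulas.

The function $\sum c_et_e$ is constant on $P_1$. So the limit equals $1$ if and only if $t^\infty=(\mu_eu_e)_e$. At this point the gradient of $\sum_e\mu_eu_e\log t_e$ is $(1,\dots,1)$. Hence the limit equals $1$ if and only if $(1,\dots,1)$ is orthogonal to all circulations. The vectors orthogonal to all circulations are exactly those of the form $(f(i')-f(i))_{(i,i')\in E}$ for a function $f\colon I\to\bR$. This proves the last assertion.
\end{proof}

\begin{example}
Let $Q_j$ have three vertices, with $j$ arrows for each of the pairs $(1,2)$, $(2,3)$ and $(1,3)$. Let $\mathbf d=(d,d,d)$. Then $P_1=\{d^2(x,x,2-x)\mid 0\leq x\leq2\}$, and $x^2(2-x)$ is largest at $x=\frac43$. Thus, for every $d$, the variety $M(Q_j,\mathbf d)$ is K-unstable for $j\gg0$, and its stability threshold tends to $\frac34$. By Theorem \ref{thm:quiver}, it carries a non-trivial K\"ahler--Ricci soliton for $j\gg0$.
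\end{example}

\end{document}
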